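\documentclass[11pt,oneside]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.05in]{geometry}
\allowdisplaybreaks[2]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The exact constant in the corona theorem]{Sharp Riesz inequalities with holomorphic weights and the exact constant in the corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For holomorphic vectors $f$ on the unit disk with $\delta\le|f|\le1$, we find the best constant in the weighted Riesz inequality $\norm h_2\le C\norm{P_+(\overline fh)}_2$. Equivalently, we find the best bound for the solution in Carleson's corona theorem. For any number of generators greater than one, it is
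\[
 C_\delta=\sqrt{r^2\cosh^2r-\sinh^2r},
 \qquad\text{where}\quad \cosh r+\frac{\sinh r}{r}=\frac{e}{\delta^2}.
\]
In particular $C_\delta\sim2e\,\delta^{-2}\log(1/\delta)$ as $\delta\to0$, so the logarithm in Uchiyama's estimate cannot be improved. We also solve the problem of ideals of $H^\infty$, by characterizing the nondecreasing functions $\varphi$ for which $|h|\le\varphi(|f|)$ forces $h$ into the ideal generated by $f$. The upper bound comes from an explicit plurisubharmonic minorant. The lower bounds come from Poletsky's theorem on analytic discs and a reduction to differential inequalities.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

We write $m$ for normalized arc length on the boundary $\T$ of the unit disk $\D$. The projections onto the nonnegative and the negative Fourier frequencies are $P_+$ and $P_-$. The space $E=\ell^2_n$, $2\le n\le\infty$, carries its Euclidean norm $|\cdot|$, an inner product $\ip zw$ linear in $z$, and the bilinear form $z\cdot w=\sum z_jw_j$. All norms of $E$-valued functions are formed with $|\cdot|$. Our weights are the holomorphic maps $f:\D\to E$ such that
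\begin{equation}\label{eq:corona-condition}
 \delta\le|f(\zeta)|\le1,\qquad \zeta\in\D.
\end{equation}

Exact constants for conjugate functions and Riesz projections are usually obtained from pointwise inequalities containing a subharmonic or plurisubharmonic term. This is how Pichorides \cite{Pichorides} computed the norm of the conjugation operator, and Hollenbeck and Verbitsky \cite{HV} that of $P_+$. Kalaj \cite{Kalaj} treated the pair $(P_+,P_-)$, and Fu and Li \cite{FuLi} the contractivity of $P_+$ between different Lebesgue spaces. Kalaj and Gjokaj \cite{KG} recently found the norm of $F\mapsto(P_+F,\sqrt c\,P_-F)$ for $1<p<2$. There the weights on the two components are constants.

With a holomorphic vector weight the problem is difficult already for $p=2$. By the Toeplitz corona theorem (see \cite{Rosenblum,Nikolski}), the inequality
\[
 \norm h_2\le C\norm{P_+(\overline fh)}_2,\qquad h\in H^2,
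\]
holds precisely when the equation $f\cdot g=1$ has a holomorphic solution with $\norm g_\infty\le C$. That \eqref{eq:corona-condition} guarantees a bounded solution is Carleson's corona theorem \cite{Carleson}. Building on Wolff's proof (see \cite{Garnett}), Rosenblum \cite{Rosenblum}, Tolokonnikov \cite{Tolokonnikov} and Uchiyama \cite{Uchiyama} obtained bounds independent of $n$.

The size of the best bound has been studied since that time. Uchiyama's estimate has order $\delta^{-2}\log(1/\delta)$. Its numerical constant was lowered by Trent \cite{Trent} and by Treil and Wick \cite{TW}, who reached
\[
 \bigl(\sqrt{1+e^2}+\sqrt e+\sqrt2\,e\bigr)\,\delta^{-2}\log\delta^{-2}+\delta^{-1}
\]
for small $\delta$. Tolokonnikov gave a lower bound of order $\delta^{-2}$, which Treil \cite{Treil2002} raised to $\delta^{-2}\log\log(1/\delta)$. To our knowledge, even the order of growth has remained undetermined.

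A closely related question is the problem of ideals: for which nondecreasing $\varphi$ does $|h|\le\varphi(|f|)$ imply that $f\cdot g=h$ has a bounded holomorphic solution? Wolff showed that $\varphi(s)=s^3$ has this property and asked about $s^2$. Treil \cite{Treil2002} showed that $s^2$ does not. He later proved \cite{Treil2007} that $s^2\psi(\log s^{-2})$ does, whenever $\psi$ is bounded, nonincreasing and integrable on $[0,\infty)$.

In this paper we answer both questions. We compute the best constant in the corona theorem for every $\delta$ and every $n\ge2$, and we give a necessary and sufficient condition in the problem of ideals.

The proof rests on one observation. The obstacle attached to the corona problem has so many symmetries that its plurisubharmonic envelope is determined by a function of one real variable. Plurisubharmonicity then becomes an autonomous differential inequality, which can be integrated. Its extremal solution gives the upper bound, and Poletsky's theorem \cite{Poletsky} shows that nothing is lost.

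Several ingredients are due to others. The use of duality and of the derivatives of $\overline f/|f|^2$ comes from Wolff's proof, and the use of $\log|f|^2$ from Uchiyama's. The auxiliary subharmonic functions in \cite{TW,Treil2007} are the closest predecessors of our minorant. For conjugate functions, the principle that minorants give the exact constant goes back to Cole; see \cite{Gamelin}.

Fix $0<\delta<1$. Let $r>1$ be the unique solution of
\begin{equation}\label{eq:r}
 \cosh r+\frac{\sinh r}{r}=\frac e{\delta^2};
\end{equation}
the left side is increasing and equals $e$ at $r=1$. Put
\begin{equation}\label{eq:constants}
 Y_\delta=\sqrt{r^2-1}\,\cosh r,\qquad
 C_\delta=\sqrt{1+Y_\delta^2}=\sqrt{r^2\cosh^2r-\sinh^2r}.
\end{equation}
Both depend continuously on $\delta$. We call $f$ \emph{inner} if $|f|=1$ almost everywhere on $\T$.

\begin{mainthm}[Sharp corona theorem]\label{thm:main}
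Let $2\le n\le\infty$ and $0<\delta<1$. For every holomorphic $f:\D\to E$ satisfying \eqref{eq:corona-condition} there is a holomorphic $g:\D\to E$ with
\begin{equation}\label{eq:bezout}
 f\cdot g=1,\qquad \norm g_\infty\le C_\delta.
\end{equation}
No smaller constant is possible, even for rational inner $f$ with two components. Moreover, some $f$ with two components satisfies \eqref{eq:corona-condition} and admits no solution of norm less than $C_\delta$.
\end{mainthm}

The formula yields
\begin{equation}\label{eq:asymptotics}
 C_\delta=\frac e{\delta^2}\left(\log\frac2{\delta^2}+O\Bigl(\frac1{\log(1/\delta)}\Bigr)\right),
 \qquad\delta\to0.
\end{equation}
Thus the true order is $\delta^{-2}\log(1/\delta)$, already for two generators.

\begin{corollary}[Sharp Riesz inequalities with holomorphic weights]\label{cor:riesz}
Let $f$ satisfy \eqref{eq:corona-condition}. For every $h\in H^2$,
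\begin{equation}\label{eq:riesz}
 \norm h_2\le C_\delta\norm{P_+(\overline fh)}_2,\qquad
 \norm{P_-(\overline fh)}_2\le Y_\delta\norm{P_+(\overline fh)}_2.
\end{equation}
For $1\le p\le\infty$ and $h\in H^p$, the equation $f\cdot g=h$ has a holomorphic solution with $\norm g_p\le C_\delta\norm h_p$. Each of these constants is the best possible, for every $\delta$, $n$ and $p$.
\end{corollary}

To state the pointwise inequality from which these bounds follow, define $y_\delta$ on $(0,\infty)$ parametrically by
\begin{equation}\label{eq:profile}
 t=\log\Bigl(\cosh x+\frac{\sinh x}r\Bigr)-\frac xr,\qquad
 y_\delta(t)=\sqrt{r^2-1}\,\cosh x,\qquad x>0.
\end{equation}
For $z,w\in E$ with $|z|>\delta$, set
\begin{equation}\label{eq:U}
 U_\delta(z,w)=\Rea\frac{\ip wz}{|z|^2}
 +\frac{\sqrt{|z|^2|w|^2-|\ip wz|^2}}{|z|^2}\;
 y_\delta\Bigl(\log\frac{|z|^2}{\delta^2}\Bigr).
\end{equation}
When $n=\infty$, we call a continuous function plurisubharmonic if its composition with every holomorphic map of one variable is subharmonic.

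\begin{mainthm}[The corona minorant]\label{thm:pointwise}
The function $U_\delta$ is continuous and plurisubharmonic on $\{|z|>\delta\}\times E$, and $U_\delta(z,0)=0$. If $\delta<|z|\le1$, then
\begin{equation}\label{eq:pointwise}
 U_\delta(z,w)+\Rea\lambda\le C_\delta\,|w+\lambda z|,
 \qquad w\in E,\ \lambda\in\C.
\end{equation}
\end{mainthm}

The same reduction, with one more variable, settles the problem of ideals.

\begin{mainthm}[The problem of ideals]\label{thm:ideals}
Let $\varphi:[0,1]\to[0,\infty)$ be nondecreasing, and let $2\le n<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] If $f_1,\dots,f_n,h\in H^\infty$ satisfy $|f|\le1$ and $|h|\le\varphi(|f|)$ on $\D$, then $h$ lies in the ideal of $H^\infty$ generated by $f_1,\dots,f_n$.
\item[(ii)] One has
\begin{equation}\label{eq:dini}
 \int_0^1\ \sup_{0<t\le s}\frac{\varphi(t)}{t^2}\ \frac{ds}s<\infty.
\end{equation}
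\end{enumerate}
\end{mainthm}

The implication (ii)$\Rightarrow$(i) follows from Treil's theorem \cite{Treil2007}; the new statement is its converse. For example, (i) fails for $\varphi(s)=s^2/\log(e/s)$. We note that our counterexamples and nearly extremal functions come from an existence theorem and are not given by formulas.

Section~\ref{sec:scalar} solves the differential inequality. Section~\ref{sec:minorant} identifies it with plurisubharmonicity and derives Theorem~\ref{thm:pointwise} and the upper bounds. Section~\ref{sec:sharpness} contains the lower bounds, the proof of Theorem~\ref{thm:ideals}, and the limiting cases.

\section{A sharp differential inequality}\label{sec:scalar}

Let $y$ be a real $C^2$ function on an open interval, and write $q=y'-y$. We call $y$ \emph{admissible} if, at every point,
\begin{equation}\label{eq:admissible}
 y>0,\qquad yq>1,\qquad y''(yq-1)\ge q\,(y')^2.
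\end{equation}
Admissibility is invariant under translations, and it implies $y'>y>0$. The scalar result we need describes how slowly an admissible function can grow.

\begin{lemma}[Extremal growth]\label{lem:growth}
Let $0<\delta<1$ and $L=\log\delta^{-2}$.
\begin{enumerate}
\item[(a)] The function $y_\delta$ is smooth and admissible on $(0,\infty)$, and
\begin{equation}\label{eq:profile-bound}
 1+y_\delta(t)^2\le C_\delta^2\,e^{t-L},\qquad 0<t\le L.
\end{equation}
\item[(b)] If $y$ is admissible on an open interval containing $[t_0,t_0+L]$, then $y(t_0+L)\ge Y_\delta$.
\end{enumerate}
\end{lemma}

Before proving this, we record the form in which admissibility will arise.

\begin{lemma}[An auxiliary quadratic form]\label{lem:form}
The function $y$ is admissible if and only if, at every point,
\begin{equation}\label{eq:Q}
 Q(a,\gamma,\beta):=ya^2+2y'a\gamma+y''\gamma^2+q\beta^2+2a\beta\ge0
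 \qquad\text{for all }a,\gamma,\beta\in\R.
\end{equation}
\end{lemma}

\begin{proof}
If $Q\ge0$, then taking $\gamma=0$ gives $y\ge0$, $q\ge0$ and $yq\ge1$. So under either hypothesis $y$, $q$ and $y'=y+q$ are positive. The minimum of $Q$ over $\beta$ is
\[
 \Bigl(y-\frac1q\Bigr)a^2+2y'a\gamma+y''\gamma^2.
\]
Since $y'\ne0$, this form is nonnegative exactly when $y-1/q>0$ and $y''(y-1/q)\ge(y')^2$.
\end{proof}

\subsection{A first integral and the comparison argument}
\begin{proof}[Proof of Lemma~\ref{lem:growth}]
For a $C^2$ function $y$ with $y'>0$, put $\kappa=\sqrt{1+q^2}/y'$. Using $q'=y''-y'$, we find
\begin{equation}\label{eq:kappa}
 (\log\kappa)'=\frac{qq'}{1+q^2}-\frac{y''}{y'}
 =\frac{y''(yq-1)-q\,(y')^2}{y'(1+q^2)}.
\end{equation}
Thus the last condition in \eqref{eq:admissible} says that $\kappa$ is nondecreasing.

\medskip
\noindent\emph{The solutions with constant $\kappa$.}
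For $0<c<1$ and $x>0$, set
\[
 T(c,x)=\log(\cosh x+c\sinh x)-cx,\qquad \ell(c)=\frac{\sqrt{1-c^2}}c.
\]
Then
\begin{equation}\label{eq:T-derivatives}
 T_x=\frac{(1-c^2)\sinh x}{\cosh x+c\sinh x},\qquad
 T_c=\frac{\sinh x}{\cosh x+c\sinh x}-x.
\end{equation}
Hence $T(c,\cdot)$ is an increasing diffeomorphism of $(0,\infty)$. The equation
\[
 v_c\bigl(T(c,x)\bigr)=\ell(c)\cosh x
\]
therefore defines an increasing diffeomorphism $v_c:(0,\infty)\to(\ell(c),\infty)$. Writing $q_c=v_c'-v_c$, we have
\[
 v_c'=\frac{\cosh x+c\sinh x}{c\sqrt{1-c^2}},\qquad
 q_c=\frac{c\cosh x+\sinh x}{\sqrt{1-c^2}}.
\]
It follows that
\[
 v_cq_c=\cosh^2x+\frac{\cosh x\sinh x}c>1,\qquad
 \frac{\sqrt{1+q_c^2}}{v_c'}=c.
\]
By \eqref{eq:kappa}, $v_c$ is admissible.

Now $y_\delta=v_{1/r}$, and \eqref{eq:r} says that $T(1/r,r)=L$. Thus $y_\delta(L)=Y_\delta$. For every admissible $y$,
\[
 \bigl((1+y^2)e^{-t}\bigr)'=(y^2+2yq-1)e^{-t}>0.
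\]
This gives \eqref{eq:profile-bound} and proves (a).

\medskip
\noindent\emph{Comparison.}
Let $y$ be as in (b), and put $c=\kappa(t_0)$. Since $1+q^2<yq+q^2<(y')^2$, we have $0<c<1$. The identity
\[
 (1+y^2)(1+q^2)-(y+q)^2=(yq-1)^2>0
\]
gives $c^2>1/(1+y(t_0)^2)$, that is, $y(t_0)>\ell(c)$. Hence, for $t\ge t_0$, we may write $y(t)=v_c(\theta(t))$ with a positive $C^2$ function $\theta$.

For fixed $y>0$, the function
\[
 s\longmapsto\frac{\sqrt{1+s^2}}{y+s}
\]
is strictly increasing on $s>1/y$. With $y=y(t)$, both $q(t)$ and $q_c(\theta(t))$ lie in this range, and the corresponding values are $\kappa(t)$ and $c$. Since $\kappa(t)\ge c$, we obtain $q(t)\ge q_c(\theta(t))$. Therefore $y'(t)\ge v_c'(\theta(t))$, so $\theta'\ge1$. Consequently
\begin{equation}\label{eq:comparison}
 y(t_0+L)\ge v_c(L).
\end{equation}

\medskip
\noindent\emph{Optimization in $c$.}
Put $V=v_c(L)$, and define $\rho>1$ by $V=\sqrt{\rho^2-1}\cosh\rho$. Consider the curve $\ell(s)\cosh x=V$, $x>0$, parametrized by $s\in((1+V^2)^{-1/2},1)$. Along it,
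\[
 \tanh x\,\frac{dx}{ds}=\frac1{s(1-s^2)},
\]
so $x$ increases with $s$. By \eqref{eq:T-derivatives},
\[
 \frac d{ds}T(s,x(s))
 =\frac{\cosh x}{s(\cosh x+s\sinh x)}+\frac{\sinh x}{\cosh x+s\sinh x}-x
 =\frac1s-x.
\]
This derivative is strictly decreasing, and it vanishes at the point $(s,x)=(1/\rho,\rho)$ of the curve. So $T$ is largest there. At $s=c$ its value is $L$, and hence
\[
 L\le T(1/\rho,\rho)=\log\Bigl(\cosh\rho+\frac{\sinh\rho}\rho\Bigr)-1.
\]
Comparison with \eqref{eq:r} gives $\rho\ge r$, so $V\ge Y_\delta$. Together with \eqref{eq:comparison}, this proves (b).
\end{proof}

\section{The minorant and the upper bounds}\label{sec:minorant}

\subsection{The Levi form}
We normalize the exterior product by
\[
 \ip{a\wedge b}{c\wedge d}=\ip ac\ip bd-\ip ad\ip bc.
\]
For $z,w\in E$ with $z\ne0$, put
\begin{equation}\label{eq:Psi-N}
 \Psi(z,w)=\frac{\ip wz}{|z|^2},\qquad
 w_\perp=w-\Psi(z,w)z,\qquad
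 N(z,w)=\frac{|z\wedge w|}{|z|^2}=\frac{|w_\perp|}{|z|}.
\end{equation}
Neither $\Psi$ nor $N$ changes when $z$ and $w$ are multiplied by the same nonzero scalar. Replacing $w$ by $w+\lambda z$ adds $\lambda$ to $\Psi$ and leaves $N$ unchanged. For a function $y$ on an open interval $I$, define
\[
 U^y(z,w)=\Rea\Psi(z,w)+N(z,w)\,y(\log|z|^2),\qquad \log|z|^2\in I.
\]

\begin{lemma}[Criterion for plurisubharmonicity]\label{lem:psh}
Let $y\in C^2(I)$. Then $U^y$ is plurisubharmonic if and only if $y$ is admissible.
\end{lemma}

\begin{proof}
Suppose that $y$ is admissible. Let $f,k$ be holomorphic $E$-valued functions on a plane domain, with $\sigma:=\log|f|^2\in I$. We abbreviate $\Psi(f,k)$ and $N(f,k)$ to $\Psi$ and $N$, and set
\[
 \omega=f\wedge k,\qquad \tau=f\wedge f',\qquad
 \gamma=\partial\sigma,\qquad \beta=\frac{|\tau|}{|f|^2}.
\]
The functions $\omega$ and $\tau$ are holomorphic. Differentiation gives $\partial\bar\partial\sigma=\beta^2$ and
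\begin{equation}\label{eq:Psi-derivatives}
 \bar\partial\Psi=\frac{|f|^2\ip k{f'}-\ip kf\ip f{f'}}{|f|^4}
 =\frac{\ip\omega\tau}{|f|^4},\qquad
 \partial\bar\partial\Psi=\frac{\ip{\omega'-2\gamma\omega}\tau}{|f|^4}.
\end{equation}
If $\omega\equiv0$, then $\Psi$ is holomorphic and $U^y(f,k)=\Rea\Psi$ is harmonic. Otherwise the zeros of $\omega$ are isolated. At a point where $\omega\ne0$, write
\[
 \omega'-2\gamma\omega=2a\omega+2\omega_1,\qquad \omega_1\perp\omega,
\]
and put $\nu=|\omega_1|/|\omega|$ and $A=\sqrt{|a|^2+\nu^2}$. Then $\partial\log|\omega|=a+\gamma$ and $\partial\bar\partial\log|\omega|=2\nu^2$. Since $\log N=\log|\omega|-\sigma$, we obtain
\[
 \partial\log N=a,\qquad
 \partial\bar\partial\log N=2\nu^2-\beta^2.
\]
Also $|\partial\bar\partial\Psi|\le2NA\beta$ by \eqref{eq:Psi-derivatives}. As $y$ and $y'$ are positive,
\begin{align*}
 \frac{\partial\bar\partial\,U^y(f,k)}N
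 &\ge y\bigl(|a|^2+2\nu^2-\beta^2\bigr)+2y'\Rea(a\overline\gamma)
      +y''|\gamma|^2+y'\beta^2-2A\beta\\
 &\ge yA^2-2y'A|\gamma|+y''|\gamma|^2+q\beta^2-2A\beta\\
 &=Q(A,-|\gamma|,-\beta)\ge0,
\end{align*}
where the last step is Lemma~\ref{lem:form}. Thus $U^y(f,k)$ is continuous, and subharmonic off a discrete set. It is therefore subharmonic.

For the converse, fix $\sigma\in I$ and real numbers $a,\gamma,\beta$. In the first two coordinates of $E$, take
\begin{equation}\label{eq:test}
 f(\zeta)=e^{\sigma/2+\gamma\zeta}\,(1,\beta\zeta),\qquad
 k(\zeta)=e^{\sigma/2+(2a+\gamma)\zeta}\,(0,1).
\end{equation}
Then
\begin{equation}\label{eq:test-values}
\begin{gathered}
 \Psi=\frac{\beta\overline\zeta\,e^{2a\zeta}}{1+\beta^2|\zeta|^2},\qquad
 N=\frac{e^{2a\Rea\zeta}}{1+\beta^2|\zeta|^2},\\
 \log|f|^2=\sigma+2\gamma\Rea\zeta+\log(1+\beta^2|\zeta|^2).
\end{gathered}
\end{equation}
At $\zeta=0$ this gives $\partial\bar\partial\,U^y(f,k)=Q(a,\gamma,\beta)$. If $U^y$ is plurisubharmonic, then $Q\ge0$, and Lemma~\ref{lem:form} applies.
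\end{proof}

\subsection{The pointwise inequality}
\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
Let $L=\log\delta^{-2}$. We have $U_\delta=U^y$ with $y(\sigma)=y_\delta(\sigma+L)$. So $U_\delta$ is plurisubharmonic by Lemmas~\ref{lem:growth}(a) and~\ref{lem:psh}. Its continuity and its vanishing at $w=0$ are clear from \eqref{eq:U}.

Since $U_\delta(z,w)+\Rea\lambda=U_\delta(z,w+\lambda z)$, it suffices to prove \eqref{eq:pointwise} for $\lambda=0$. Put $t=\log|z|^2+L\in(0,L]$. Orthogonality gives $|w|^2=|z|^2(|\Psi|^2+N^2)$. By the Cauchy--Schwarz inequality and \eqref{eq:profile-bound},
\[
 U_\delta(z,w)\le\sqrt{1+y_\delta(t)^2}\;\frac{|w|}{|z|}
 \le C_\delta\,e^{(t-L)/2}\frac{|w|}{|z|}=C_\delta|w|.\qedhere
\]
\end{proof}

\subsection{Integration and duality}
\begin{proof}[Upper bounds in Theorem~\ref{thm:main} and Corollary~\ref{cor:riesz}]
Assume first that $f$ is holomorphic near $\overline\D$ and that $\delta<|f|\le1$ there. Let $k$ be an $E$-valued polynomial with $k(0)=0$. Since $U_\delta(f,k)$ is subharmonic and vanishes at the origin, its integral over $\T$ is nonnegative. Hence, for any $\lambda\in L^1(\T)$, integration of \eqref{eq:pointwise} gives
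\[
 \Rea\int_\T\lambda\,dm\le C_\delta\int_\T|k+\lambda f|\,dm.
\]
We may multiply $k$ and $\lambda$ by a common unimodular constant. It follows that
\[
 k+\lambda f\longmapsto\int_\T\lambda\,dm
\]
is a well-defined linear functional of norm at most $C_\delta$ on a subspace of $L^1(\T;E)$. By the Hahn--Banach theorem, there is $g\in L^\infty(\T;E)$ with $\norm g_\infty\le C_\delta$ such that
\[
 \int_\T g\cdot k\,dm=0,\qquad
 \int_\T\lambda\,(g\cdot f)\,dm=\int_\T\lambda\,dm
\]
for all such $k$ and $\lambda$. The first identity says that $g$ has no negative Fourier frequencies. The second says that $f\cdot g=1$ on $\T$, and hence in $\D$.

For general $f$, apply this to $f(\rho_j\zeta)$ and $\delta_j$, where $\rho_j\uparrow1$ and $\delta_j\uparrow\delta$ strictly. A subsequence of the solutions converges locally uniformly in each coordinate, and hence weakly in $E$ at each point. Since $f(\rho_j\zeta)\to f(\zeta)$ in norm and $C_{\delta_j}\to C_\delta$, the limit satisfies \eqref{eq:bezout}.

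With this $g$, the function $hg$ solves the $H^p$ problem in Corollary~\ref{cor:riesz}. For $h\in H^2$ we have
\[
 h=P_+(\overline g\cdot\overline fh)=P_+\bigl(\overline g\cdot P_+(\overline fh)\bigr),
\]
which proves the first inequality in \eqref{eq:riesz}. The second follows from the first, because
\begin{equation}\label{eq:pythagoras}
 \norm{P_+(\overline fh)}_2^2+\norm{P_-(\overline fh)}_2^2
 =\norm{\overline fh}_2^2\le\norm h_2^2.\qedhere
\end{equation}
\end{proof}

\section{Sharpness and the problem of ideals}\label{sec:sharpness}

Adding zero components to $f$ does not reduce the norm of the best solution. We may therefore take $E=\C^2$ in all the lower bounds.

A \emph{disc in} a domain $\Omega\subset\C^d$ is a map, holomorphic near $\overline\D$, that sends $\overline\D$ into $\Omega$. We use the following theorem of Poletsky \cite{Poletsky}; see also \cite{BS,Rosay}. It does not require $\Omega$ to be pseudoconvex.

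\begin{theorem}[Poletsky]\label{thm:poletsky}
Let $\Phi$ be a real upper semicontinuous function on a domain $\Omega\subset\C^d$. Then
\[
 \widehat\Phi(x)=\inf\left\{\int_\T\Phi\circ F\,dm:\ F\text{ is a disc in }\Omega,\ F(0)=x\right\}
\]
is either plurisubharmonic on $\Omega$ or identically $-\infty$.
\end{theorem}

Constant discs show that $\widehat\Phi\le\Phi$.

\subsection{Nearly extremal discs}
\begin{lemma}[Existence of nearly extremal pairs]\label{lem:discs}
Let $0\le Y<Y_\delta$. There are rational maps $f,k$ with values in $\C^2$ and no poles in $\overline\D$ such that $f$ is inner, $|f|>\delta$ on $\overline\D$, $k(0)=0$, and
\begin{equation}\label{eq:violation}
 \left|\int_\T\Psi(f,k)\,dm\right|>Y\int_\T N(f,k)\,dm.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega=\{z\in\C^2:\delta<|z|<1\}\times\C^2$ and $\Phi=\Rea\Psi+YN$. We claim that $\int_\T\Phi(f,k)\,dm<0$ for some disc $(f,k)$ in $\Omega$ with $k(0)=0$.

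Suppose not. Then $\widehat\Phi(z,0)=0$ for every $z$, so $\widehat\Phi$ is plurisubharmonic by Theorem~\ref{thm:poletsky}. For a unitary matrix $V$, a number $s>0$ and $\lambda\in\C$, each of the maps
\[
 (f,k)\mapsto(Vf,Vk),\qquad (f,k)\mapsto(f,sk),\qquad (f,k)\mapsto(f,k+\lambda f)
\]
permutes the discs in $\Omega$. Therefore
\begin{equation}\label{eq:symmetries}
\begin{gathered}
 \widehat\Phi(Vz,Vw)=\widehat\Phi(z,w),\qquad
 \widehat\Phi(z,sw)=s\,\widehat\Phi(z,w),\\
 \widehat\Phi(z,w+\lambda z)=\widehat\Phi(z,w)+\Rea\lambda.
\end{gathered}
\end{equation}
The last identity gives $\widehat\Phi(z,w)=\Rea\Psi(z,w)+\widehat\Phi(z,w_\perp)$. A unitary matrix takes $(z,w_\perp)$ to $(|z|e_1,|w_\perp|e_2)$. Consequently
\[
 \widehat\Phi=U^y,\qquad
 y(\sigma)=\widehat\Phi(e^{\sigma/2}e_1,e^{\sigma/2}e_2),\qquad -L<\sigma<0,
\]
where $L=\log\delta^{-2}$. The function $y$ is upper semicontinuous, and $y\le Y$ because $\widehat\Phi\le\Phi$. The subharmonic function
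\[
 \lambda\longmapsto\widehat\Phi(e^{\sigma/2}e_1,\lambda e^{\sigma/2}e_2)
\]
vanishes at $0$ and equals $y(\sigma)$ on $\T$. Thus $0\le y\le Y$.

Let $\chi$ be a smooth probability density supported in $(-\varepsilon,\varepsilon)$. Since $\Psi$ and $N$ are unchanged by a common dilation of $z$ and $w$,
\[
 \int_\R\widehat\Phi(e^{s/2}z,e^{s/2}w)\chi(s)\,ds=U^{y_\varepsilon}(z,w),
 \qquad
 y_\varepsilon(\sigma)=\int_\R y(\sigma+s)\chi(s)\,ds.
\]
The function $y_\varepsilon$ is smooth on $(-L+\varepsilon,-\varepsilon)$ and is at most $Y$. As an average of plurisubharmonic functions, $U^{y_\varepsilon}$ is plurisubharmonic. Hence $y_\varepsilon$ is admissible by Lemma~\ref{lem:psh}. Lemma~\ref{lem:growth}(b) now gives $Y\ge Y_{\delta'}$ whenever $0<\log(\delta')^{-2}<L-2\varepsilon$. Letting $\varepsilon\downarrow0$ and $\delta'\downarrow\delta$, we reach $Y\ge Y_\delta$. This contradiction proves the claim.

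The disc in the claim satisfies \eqref{eq:violation}. By Taylor approximation, we may assume that $f$ and $k$ are polynomials. The Fej\'er--Riesz theorem supplies a polynomial $o$ without zeros in $\overline\D$ such that $|o|=|f|$ on $\T$. Then $|o|<1$ on $\overline\D$. Thus $f/o$ is inner and $|f/o|>\delta$ on $\overline\D$. Replacing $(f,k)$ by $(f/o,k/o)$ changes neither $\Psi$ nor $N$.
\end{proof}

\begin{proof}[Sharpness in Theorem~\ref{thm:main} and Corollary~\ref{cor:riesz}]
Let $1\le M<C_\delta$ and $Y=\sqrt{M^2-1}$, and take $f,k$ from Lemma~\ref{lem:discs}. On $\T$ we have $\Psi=\overline f\cdot k$ and $N=|k_\perp|$. Choose $\varepsilon>0$ so small that \eqref{eq:violation} remains true with $N+\varepsilon$ in place of $N$. Let $\mu$ be the probability measure proportional to $(N+\varepsilon)\,dm$.

Suppose that $G\in H^1(\C^2)$ and $f\cdot G=1$. On $\T$, write $G=\overline f+b$. Then $f\cdot b=0$, and so $|G|^2=1+|b|^2$. Since $k(0)=0$,
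\[
 0=\int_\T G\cdot k\,dm=\int_\T\Psi\,dm+\int_\T b\cdot k_\perp\,dm.
\]
It follows that $\int_\T|b|\,d\mu>Y$. By Jensen's inequality,
\begin{equation}\label{eq:lower}
 \int_\T|G|\,d\mu=\int_\T\sqrt{1+|b|^2}\,d\mu>\sqrt{1+Y^2}=M.
\end{equation}
In particular, every bounded solution has norm greater than $M$. This proves sharpness in Theorem~\ref{thm:main}, and in the case $p=\infty$ of Corollary~\ref{cor:riesz}.

For $1\le p<\infty$, let $h$ be an outer function with $|h|^p\,dm=d\mu$. Then $\norm h_p=1$ and $h^{\pm1}\in H^\infty$. If $g\in H^p(\C^2)$ and $f\cdot g=h$, then \eqref{eq:lower} applies to $G=g/h$. Hence
\[
 \norm g_p=\norm G_{L^p(\mu)}>M\norm h_p.
\]

Finally, $h\mapsto P_+(\overline fh)$ is the adjoint of the operator $g\mapsto f\cdot g$ from $H^2(\C^2)$ to $H^2$. If the first inequality in \eqref{eq:riesz} held with constant $M$, this operator would have a right inverse of norm at most $M$. We have just shown that it does not. Since $f$ is inner, \eqref{eq:pythagoras} is an equality, so the second inequality in \eqref{eq:riesz} fails with constant $Y$.
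\end{proof}

\subsection{Attainment of the constant}
The next lemma combines a sequence of examples into one. Its proof is a standard use of Mergelyan's theorem.

\begin{lemma}[Gluing]\label{lem:gluing}
Let $F_1,F_2,\dots$ be discs in a domain $\Omega\subset\C^d$, and let $\varepsilon_j>0$. There are a holomorphic map $F:\D\to\Omega$ and discs $\theta_j$ in $\D$ such that $|F\circ\theta_j-F_j|<\varepsilon_j$ on $\overline\D$ for all $j$.
\end{lemma}

\begin{proof}
Put
\[
 D_j=\{|\zeta-3j|\le1\},\qquad R_j=\{|\zeta|\le3j+1\},\qquad
 X=[2,\infty)\cup\bigcup_{j\ge1}D_j.
\]
Call a continuous map $P:R_j\to\C^d$ \emph{$j$-good} if $P(X\cap R_j)\subset\Omega$ and $|P(\zeta)-F_i(\zeta-3i)|<\varepsilon_i$ on $D_i$ for all $i\le j$. This is an open condition in the uniform norm.

A Taylor polynomial of $F_1(\zeta-3)$ of high degree gives a $1$-good polynomial map $P_1$. Given a $j$-good polynomial map $P_j$, choose $0<\eta_j<1$ so that every continuous map within $\eta_j$ of $P_j$ on $R_j$ is $j$-good. On
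\[
 R_j\cup[3j+1,3j+2]\cup D_{j+1},
\]
define a continuous map equal to $P_j$ on $R_j$, to $F_{j+1}(\zeta-3j-3)$ on $D_{j+1}$, and to a path in $\Omega$ on the segment. This compact set has connected complement. By Mergelyan's theorem there is a $(j+1)$-good polynomial map $P_{j+1}$ with
\[
 |P_{j+1}-P_j|<2^{-j-1}\min\{\eta_1,\dots,\eta_j\}\qquad\text{on }R_j.
\]
The maps $P_j$ converge locally uniformly to an entire map $P$, which is $j$-good for every $j$.

The open set $P^{-1}(\Omega)$ contains $X$. It therefore contains a neighborhood of $X$ of the form $W=\{x+iy:x>x_0,\ |y|<b(x)\}$, with $b$ positive and continuous. The domain $W$ is simply connected and is not $\C$. Let $\phi:\D\to W$ be a conformal bijection, and take $F=P\circ\phi$ and $\theta_j(\zeta)=\phi^{-1}(\zeta+3j)$.
\end{proof}

We combine this lemma with a consequence of Montel's theorem:
\begin{equation}\label{eq:open}
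 \parbox{0.8\textwidth}{if $f\cdot g=h$ has no holomorphic solution with $\norm g_\infty\le M$, then the same is true for all holomorphic data uniformly close to $(f,h)$.}
\end{equation}

\begin{proof}[The last assertion of Theorem~\ref{thm:main}]
Let $M_j\uparrow C_\delta$ strictly. Multiplying the rational inner examples by constants slightly less than $1$, we obtain discs $f_j$ in $\{\delta<|z|<1\}\subset\C^2$ for which $f_j\cdot g=1$ has no solution of norm at most $M_j$. Apply Lemma~\ref{lem:gluing}, with $\varepsilon_j$ chosen according to \eqref{eq:open}, and call the resulting map $f$. If $f\cdot g=1$, then $(f\circ\theta_j)\cdot(g\circ\theta_j)=1$. Hence $\norm g_\infty>M_j$ for every $j$.
\end{proof}

\subsection{The problem of ideals}
\begin{proof}[Proof of Theorem~\ref{thm:ideals}]
Treil's theorem \cite{Treil2007} states that (i) holds for $\varphi(s)=s^2\psi(\log s^{-2})$ if $\psi\ge0$ is bounded, nonincreasing and integrable on $[0,\infty)$. Under \eqref{eq:dini}, the function
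\[
 \psi(x)=\sup_{0<t\le e^{-x/2}}\frac{\varphi(t)}{t^2}
\]
has these properties. Moreover $\varphi(0)=0$, and $\varphi(s)\le s^2\psi(\log s^{-2})$ for $0<s\le1$. Thus (ii) implies (i).

Now suppose that the integral in \eqref{eq:dini} diverges. Then $\varphi>0$ on $(0,1]$. The function $t\mapsto\int_{1/2}^1\varphi(st)\,ds$ is nondecreasing, continuous on $(0,1]$, and lies between $\frac12\varphi(t/2)$ and $\varphi(t)$. Replacing $\varphi$ by it, we may assume that $\varphi$ is continuous on $(0,1]$. Put $a_i=e^{4i}\varphi(e^{-2i})$. Since $\varphi(t)/t^2\le e^4a_i$ for $e^{-2i-2}\le t\le e^{-2i}$, divergence of the integral implies $\sum_{j\ge1}\sup_{i\ge j}a_i=\infty$. By monotone convergence,
\begin{equation}\label{eq:divergence}
 S_J:=\sum_{j=1}^J\ \max_{j\le i\le J}a_i\longrightarrow\infty
 \qquad\text{as }J\to\infty.
\end{equation}

Consider the domain
\[
 \Omega_0=\{(z,v)\in\C^2\times\C:\ 0<|z|<1,\ 0<|v|<\varphi(|z|)\}.
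\]
We claim that for every $M>0$ there is a disc $(f,h)$ in $\Omega_0$ for which $f\cdot g=h$ has no solution with $\norm g_\infty\le M$. Granting this, take such a disc for each $M=1,2,\dots$. Lemma~\ref{lem:gluing} and \eqref{eq:open} then give a holomorphic map $(f,h):\D\to\Omega_0$ for which there is no bounded solution. So (i) fails.

\medskip
\noindent\emph{The envelope.}
Suppose that the claim is false for some $M$. On $\Omega_0\times\C^2$, let
\[
 \Phi(z,v,w)=\Rea\bigl(v\Psi(z,w)\bigr)+M|w_\perp|.
\]
Let $(f,h,k)$ be a disc in this domain with $k(0)=0$, and let $g$ solve $f\cdot g=h$ with $\norm g_\infty\le M$. Then
\[
 0=\int_\T g\cdot k\,dm=\int_\T\bigl(h\Psi(f,k)+g\cdot k_\perp\bigr)\,dm,
\]
so $\int_\T\Phi(f,h,k)\,dm\ge0$. Thus $\widehat\Phi(z,v,0)=0$, and $\widehat\Phi$ is plurisubharmonic by Theorem~\ref{thm:poletsky}.

The first two symmetries in \eqref{eq:symmetries} still hold. By the mean value property of $h$, the substitution $w\mapsto w+\lambda z$ now adds $\Rea(\lambda v)$ to $\widehat\Phi$. In addition, $\widehat\Phi$ is invariant under $(v,w)\mapsto(e^{i\alpha}v,e^{-i\alpha}w)$ for real $\alpha$. The argument of Lemma~\ref{lem:discs} therefore gives
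\begin{equation}\label{eq:ideal-envelope}
 \widehat\Phi(z,v,w)=\Rea\bigl(v\Psi(z,w)\bigr)+|z\wedge w|\,u_0(\log|z|^2,\log|v|).
\end{equation}
Here $u_0$ is upper semicontinuous and satisfies $0\le u_0(\sigma,\eta)\le Me^{-\sigma/2}$ on
\[
 \mathcal R=\{(\sigma,\eta):\ \sigma<0,\ \eta<\log\varphi(e^{\sigma/2})\}.
\]

Let $\mathcal R'=\mathcal R\cap\{\sigma<-1\}$, and let $\chi$ be a smooth probability density supported in $(0,1)\times(-1,0)$. Since $\varphi$ is nondecreasing, translation by a point $(s,t)$ of this square maps $\mathcal R'$ into $\mathcal R$. Average the functions $\widehat\Phi(e^{s/2}z,e^tv,e^{s/2-t}w)$ against $\chi(s,t)$. The result is plurisubharmonic and has the form \eqref{eq:ideal-envelope}, with $u_0$ replaced by
\[
 u(\sigma,\eta)=\iint e^{s-t}u_0(\sigma+s,\eta+t)\chi(s,t)\,ds\,dt.
\]
This function is smooth on $\mathcal R'$, and
\begin{equation}\label{eq:u-bound}
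 0\le u\le e^2Me^{-\sigma/2}.
\end{equation}

\medskip
\noindent\emph{The differential inequalities.}
Take the maps \eqref{eq:test} with $a=-\gamma$, and divide $k$ by $e^\sigma$, so that $|f\wedge k|=1$. Let $h(\zeta)=e^{\eta+2d\zeta}$ with $d$ real. By \eqref{eq:test-values}, subharmonicity at $\zeta=0$ gives
\[
 u_{\sigma\sigma}\gamma^2+2u_{\sigma\eta}\gamma d+u_{\eta\eta}d^2
 +u_\sigma\beta^2+2e^{\eta-\sigma}\beta(d-\gamma)\ge0
\]
for all real $\gamma,d,\beta$. In particular,
\begin{equation}\label{eq:u-inequalities}
 u_{\eta\eta}\ge0,\qquad u_\sigma\ge0,\qquad
 u_\sigma u_{\sigma\sigma}\ge e^{2\eta-2\sigma}.
\end{equation}
For fixed $\sigma$, the function $u(\sigma,\cdot)$ is convex and bounded on a half-line extending to $-\infty$. It is therefore nondecreasing. So $u$ is nondecreasing in each variable.

If $(\sigma_0,\eta)\in\mathcal R'$ and $\sigma_0+1\le\sigma<-1$, integration of the last inequality in \eqref{eq:u-inequalities} gives
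\[
 u_\sigma(\sigma,\eta)^2\ge e^{2\eta}\bigl(e^{-2\sigma_0}-e^{-2\sigma}\bigr),
\]
and hence
\begin{equation}\label{eq:slope}
 u_\sigma(\sigma,\eta)\ge\tfrac12e^{\eta-\sigma_0}.
\end{equation}

\medskip
\noindent\emph{Summation.}
Fix $J$. For $1\le j\le J$, let $i(j)$ be the least index in $[j,J]$ at which $a_i$ is largest, and put
\[
 \eta_j=\log\varphi(e^{-2i(j)})-1.
\]
The sequence $i(j)$ is nondecreasing, so $\eta_j$ is nonincreasing. The point $(-4i(j),\eta_j)$ lies in $\mathcal R'$. By \eqref{eq:slope} with $\sigma_0=-4i(j)\le-4j$,
\[
 u(-4j+2,\eta_j)-u(-4j+1,\eta_j)\ge\frac{a_{i(j)}}{2e}.
\]
For $j\ge2$, monotonicity in $\sigma$ and then in $\eta$ gives
\[
 u(-4j+2,\eta_j)\le u(-4j+5,\eta_j)\le u\bigl(-4(j-1)+1,\eta_{j-1}\bigr).
\]
Adding these inequalities and using \eqref{eq:u-bound}, we obtain
\[
 \frac{S_J}{2e}\le u(-2,\eta_1)\le e^3M.
\]
Since $J$ is arbitrary, this contradicts \eqref{eq:divergence}. The claim follows.
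\end{proof}

\subsection{The two limits and the classical normalization}
Let $L=\log\delta^{-2}$. Eliminating $\cosh r$ between \eqref{eq:r} and \eqref{eq:constants}, we get
\[
 C_\delta=\frac{e\,r}{\delta^2}\left(\frac{r-\tanh r}{r+\tanh r}\right)^{1/2}.
\]
As $\delta\to0$, equation \eqref{eq:r} gives $r=L+1+\log2+O(1/L)$, while the last display gives $\delta^2C_\delta/e=r-1+O(1/r)$. This proves \eqref{eq:asymptotics}.

As $\delta\to1$, we have $r-1=eL/\cosh1+O(L^2)$. Hence
\[
 C_\delta^2=1+(1+e^2)L+O(L^2).
\]

The corona theorem is often stated under the hypotheses $\norm{f_j}_\infty\le1$ and $\max_j|f_j|\ge\delta$. For fixed $2\le n<\infty$, these differ from \eqref{eq:corona-condition} only by factors depending on $n$. By Theorem~\ref{thm:main}, the best bound for $\max_j\norm{g_j}_\infty$ in that formulation also has order $\delta^{-2}\log(1/\delta)$ as $\delta\to0$.

\end{document}
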